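# Quantum Adams operations and the K-theoretic quantum Hikita conjecture for all quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bai and Lee defined quantum Adams operators in quasimap K-theory and identified those of line bundles with $k$-curvatures. They used this to prove a K-theoretic quantum Hikita conjecture at roots of unity for abelian gauge theories. We determine the operators of arbitrary descendants and prove the conjecture for every quiver gauge theory, with integer coefficients. Loops, multiple arrows and non-isolated fixed points are allowed.

## 1. Introduction

Let $X$ be the Higgs branch of a gauge theory $(G,N)$. Bai and Lee [BL] construct quantum Adams operators on the quasimap K-theory of $X$. Their Theorem 1.7 identifies the operator of a line bundle with the $k$-curvature of the Kähler $q$-difference connection.

Their Conjecture 1.8 describes all the operators. It says that the Kähler module at $\hbar=q$ is the module of graded traces of the K-theoretic Coulomb branch, and that at roots of unity the quantum Adams operators become Lonergan's Frobenius centre.

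**Best previous results.**

- The conjecture is proved in [BL] for abelian $G$; see also [Zh, Appendix B]. Koroteev and Smirnov [KS] determine the spectra of the $k$-curvatures of Nakajima varieties.
- In cohomology, Dinkins, Karpov and Krylov [DKK] prove a quasimap form of the quantum Hikita conjecture of [KMP] for ADE quivers with minuscule framing and for the Jordan quiver. Their method needs isolated fixed points, and they leave K-theory as a further direction.
- Without Kähler variables, the preprint [OA] proves the cohomological Hikita conjecture for all quivers, and [VV] deduces the quantized form from such a statement. Non-quantum K-theoretic versions are treated in [DK].

**What is new.**

- Theorem A extends [BL, Theorem 1.7] from line bundles to all descendants.
- Theorem B proves all three parts of the Bai–Lee conjecture for every quiver, every generic stability condition and every $k\ge2$.
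- Theorem C presents the Kähler module by generators and relations, with $\hbar$ and $q$ independent.

The conventions under which the conjecture is read are listed after Theorem B. Gauge theories that do not come from quivers are not covered by Theorems B and C.

**Borrowed ideas.** Comparing both sides as quotients of the space of descendants is the formulation of [DKK]. They also record Lee's expectation of a statement like Theorem A, whose Gromov–Witten analogue is due to Xu [Xu]. Sliding the marked points is the idea of [BL, §5.2].

Lemma 4.2 adapts the window argument of [SV, HLS], and Lemma 5.1 is a form of Weekes's generation theorem [We]. The map $\Theta$ of §5.2 is the shuffle homomorphism of [FT2, Ts]; see [JN, MW] for its relation to Coulomb branches. Monopole operators at the framing vertex also appear in [OA].

## 2. Setting and statements

### 2.1. Quiver data

Fix a finite quiver with vertex set $I\ne\emptyset$, dimensions $v_i>0$ and framing dimensions $w_i$. Following Crawley-Boevey, replace the framing by a new vertex $o$ of dimension $1$, joined to $i$ by $w_i$ arrows. Put $\mathbf v=(v,1)$ and
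$$G=\prod_{i\in I}GL(V_i),\qquad N=\bigoplus_{e:i\to j}\operatorname{Hom}(V_i,V_j),\qquad M=N\oplus\hbar^{-1}N^*.$$
The torus $\mathbf T$ has coordinates $\hbar$ and $t_e$, where the flavour parameter $t_e$ scales the arrow $e$. Put $\Bbbk=\mathbb Z[t_e^{\pm1},\hbar^{\pm1}]$. Tensor products of modules are over $\Bbbk$.

Let $J$ index a homogeneous basis of $V=\bigoplus V_i$, so that $o\in J$ and each $a\in J$ has a colour $i(a)$. For $\lambda\in\mathbb Z^J$, the *type* $|\lambda|$ is the vector of its sums over each colour. We identify subsets of $J$ with their indicator vectors. A subset is *proper* if it is neither $\emptyset$ nor $J$. Cocharacters of the maximal torus $T\subset G$ form $\mathbb Z^J/\mathbb ZJ$, and $\pi_1(G)=\mathbb Z^{I\cup o}/\mathbb Z\mathbf v$.

Let $\mathsf P$ be the degree zero part of $\Bbbk[x_a^{\pm1}:a\in J]$. Let $W$ be the Weyl group and $W_\lambda$ the stabilizer of $\lambda$. Then $R=\mathsf P^W=K_{G\times\mathbf T}(\mathrm{pt})$. The letter $\beta$ runs over the weights $t_ex_a/x_b$ of $N$, where $e:i(b)\to i(a)$. The letter $\alpha$ runs over the roots. We write $q^\lambda x=(q^{\lambda_a}x_a)_a$.

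Fix an integral linear form $\theta$ with $\theta(\mathbf v)=0$ and $\theta(d)\ne0$ for $0<d<\mathbf v$. A point of $M$ is *stable* if all its nonzero proper subrepresentations have $\theta>0$. With $\mu$ the moment map, put
$$Z=\mu^{-1}(0),\qquad X=(Z\cap M^s)/G.$$
We assume $X\neq\emptyset$.

Let $\Sigma\subset\pi_1(G)$ be a finitely generated monoid with $\theta>0$ on $\Sigma\setminus0$, containing every $0<d<\mathbf v$ with $\theta(d)>0$. For the usual stability condition ($\theta_i=1$ for $i\in I$) one can take $\Sigma=\mathbb N^I$. Put
$$\tilde\Lambda=\Bbbk[q^{\pm1}][[z^\Sigma]],\qquad \Lambda=\tilde\Lambda/(q-\hbar)=\Bbbk[[z^\Sigma]].$$
These are Noetherian domains. The ideal $\mathfrak m$ of series without constant term lies in the Jacobson radical.

### 2.2. Quasimaps

The input point of $\mathbb P^1$ is $0$, the output point is $\infty$, and $L|_0=q^{\deg L}L|_\infty$ for an equivariant line bundle $L$. We use the polarization $\mathcal T=N-\mathfrak g$.

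We drop the constant $K_X^{1/2}$ and absorb $(-q\hbar^{-1/2})^{\deg\mathcal T}$ into $z$. By Serre duality [Ok, §6.1], the symmetrized virtual structure sheaf then becomes
$$\hat{\mathcal O}=(-q)^{-\deg\mathcal T}\,\mathcal O_{\rm vir}\otimes\det H^\bullet(\mathcal T(-0))^{-1}.$$
The capped vertex with descendant $\sigma$ is
$$\hat V^\sigma=\sum_dz^d\,\mathrm{ev}_{\infty*}\big(\mathsf{QM}^d_{\mathrm{rel}\,\infty},\ \hat{\mathcal O}\otimes\sigma|_0\big)=\sigma|_X+O(z).$$
Its coefficients lie in $K_{\mathbf T}(X)[q^{\pm1}]$, since $\mathrm{ev}_\infty$ is proper. We extend $\hat V$ linearly over $\tilde\Lambda$. All degrees lie in $\Sigma$, because on each component of the domain the Harder–Narasimhan filtration of the tautological bundle consists of subrepresentations.

A class $\mathcal I$ on $\mathsf{QM}_{\mathrm{rel}\,0,\infty}$ defines an operator $\langle\mathcal I\rangle$: push $\sum z^d\hat{\mathcal O}\otimes\mathcal I$ forward to $X\times X$ and precompose with the inverse gluing operator. Let $\pi$ be the contraction of the bubbles, and let $\mathrm{ev}_k$ be evaluation at the $k$-th roots of unity. As in [BL], put
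$$\mathbf M_L=\langle\det H^\bullet(L\otimes\pi^*\mathcal O_\infty)\rangle,\qquad Q\Psi^k_\tau=\langle\mathrm{ev}_k^*\,\tau^{\boxtimes k}\rangle .$$
The second operator is $\mu_k$-equivariant, so it is defined modulo $q^k-1$. Its reduction modulo the cyclotomic polynomial $\Phi_k(q)$ is the descendant quantum Adams operator $Q\psi^k_\tau$. A character $L$ of $G$ acts by the Kähler difference operator $(\nabla_LF)(z)=(\mathbf M_LF)(q^Lz)$.

We use the following known facts.

**(Q1)** *Degeneration* [Ok, §6.5; BL, §3.2]. For both insertions $\mathcal I$ above,
$$\langle\mathcal I\rangle\hat V^\sigma=\sum_d z^d\,\mathrm{ev}_{\infty*}\big(\mathsf{QM}^d_{\mathrm{rel}\,\infty},\ \hat{\mathcal O}\otimes\mathcal I\otimes\sigma|_0\big).$$
Degeneration also shows that $\tau\mapsto\hat\tau=\hat V^\tau|_{q=1}$ is a ring homomorphism to the quantum K-theory ring of [PSZ].

**(Q2)** *Capping* [Ok, §7.4]. Let $V^\sigma$ be the bare vertex, defined by localization on quasimaps nonsingular at $\infty$. Then $\hat V^\sigma=\Psi V^\sigma$ in localized K-theory, for an operator $\Psi$ independent of $\sigma$.

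**(Q3)** The Kirwan map $R\to K_{\mathbf T}(X)$ is surjective [MN]; see [AO2, §2.4] and [HMSW] for the equivariant algebraic form. The class of the diagonal of $X$ is a sum of exterior products of tautological classes, and $K_{\mathbf T}(X)$ is free of finite rank over $\Bbbk$ [Na, §7.3].

The argument of [Na] allows loops. The diagonal is cut out by a regular section of a tautological bundle, its invariant part does the same on each projective component of $X^{\mathbf T}$, and the Białynicki-Birula decomposition gives freeness.

Let $M_{\rm Kah}=\Lambda\otimes K_{\mathbf T}(X)$, with the operators $\nabla_L$ specialized at $q=\hbar$.

### 2.3. The Coulomb branch

On the Coulomb side we always set $q=\hbar$. Let $\mathcal A=\bigoplus_{d\in\pi_1(G)}\mathcal A_d$ be the quantized K-theoretic Coulomb branch algebra with flavour parameters $t_e$.

Let $\mathcal D$ be the algebra of finite sums $\sum_{\lambda\in\mathbb Z^J}f_\lambda(x)u^\lambda$ with rational coefficients, where $u^\lambda f(x)=f(q^{-\lambda}x)u^\lambda$. Put
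$$\gamma_\lambda=\frac{\prod_\beta\prod_{0\le j<\langle\beta,\lambda\rangle}(1-q^{-j}\beta)}{\prod_\alpha\prod_{0\le j<\langle\alpha,\lambda\rangle}(1-q^{-j}\alpha)}.$$
For a $W_\lambda$-invariant expression, $\operatorname{Sym}$ denotes the sum of its translates over $W/W_\lambda$. Localization and the Schubert filtration give the following description ([BFN, §§5–6]; in K-theory, [FT1, §8]).

**(C)** The algebra $\mathcal A$ embeds in the $W$-invariant operators with degree zero coefficients, taken modulo $u^J=1$. It is the direct sum, over dominant cocharacters $\lambda$, of the images of $\Bbbk$-linear maps
$$\mathsf P^{W_\lambda}\ni f\longmapsto\operatorname{Sym}(f\gamma_\lambda u^\lambda)+(\text{terms lower in the dominance order}).$$
The quotient $\mathcal A/(q-1)$ is commutative.

The module of graded traces is
$$M_{\rm eq}=(\Lambda\otimes\mathcal A_0)\big/\operatorname{span}_\Lambda\{ab-z^dba:\ a\in\mathcal A_d,\ b\in\mathcal A_{-d},\ d\in\Sigma\}.$$
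A character $L$ acts on it by $f(z)\otimes a\mapsto f(q^Lz)\otimes La$. The quotient $B_z=M_{\rm eq}/(q-1)$ is a commutative ring.

Lonergan [Lo, Theorem 4.1] constructs a ring map from $\mathcal A/(q-1)$ to the centre of $\mathcal A/\Phi_k(q)$ that equals the Adams operation $\psi^k$ on $R$. Together with $z^d\mapsto z^{kd}$, it defines an action of $B_z$ on $M_{\rm eq}/\Phi_k(q)$ [BL, §6.2].

### 2.4. Results

**Theorem A.** *Let $X$ be any Higgs branch as in [BL], and let $P^k$ be the classical cyclic power. For all descendants $\tau,\sigma$,*
$$Q\Psi^k_\tau\,\hat V^\sigma=\hat V^{P^k(\tau)\sigma}\pmod{q^k-1},\qquad Q\psi^k_\tau\,\hat V^\sigma=\hat V^{\psi^k(\tau)\sigma}\pmod{\Phi_k(q)}.$$

When the Kirwan map is surjective, the $\hat V^\sigma$ span, so this determines every operator. For $\tau=L$ it gives $Q\psi^k_L=\nabla_L^k$, by (3.1) below. That is [BL, Theorem 1.7].

For a quantum K-theory class $\mathcal F=\sum z^d\hat\tau_d$, we use $Q\psi^k_{\mathcal F}=\sum z^{kd}Q\psi^k_{\tau_d}$. This is how [BL, §3] expresses the operators with relative insertions through descendants.

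**Theorem B.** *For all quiver data as in §2.1, the following hold.*

1. *The natural map $\Lambda\otimes R\to M_{\rm eq}$ and the map $\hat V:\Lambda\otimes R\to M_{\rm Kah}$ are surjective and have the same kernel. They induce an isomorphism $M_{\rm eq}\cong M_{\rm Kah}$ of $q$-difference modules.*
2. *Modulo $q-1$, this is a ring isomorphism from $B_z$ to the quantum K-theory ring of $X$ at $\hbar=1$.*
3. *For every $k\geq2$, its reduction modulo $\Phi_k(q)$ takes Lonergan's action of $B_z$ to the action of the quantum Adams operators.*

*The same holds for any subtorus of the flavour torus, including the trivial one.*

**Conventions.** The sign of $q$ and the normalization of $\mathcal A$ reproduce the rank one formulas of [BL, §6.3]. As there, $z$ is the shifted Kähler variable. For even $k$ this fixes a sign in the substitution $z^d\mapsto z^{kd}$.

Bai and Lee index $z$ by the monoid generated by the Kähler roots. We use $\Sigma$, for example one variable for each vertex. This monoid can be larger, and we make no claim about smaller ones.

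Setting $z=0$ and letting $\Sigma$ grow gives an integral, quantized K-theoretic Hikita isomorphism
$$\mathcal A_0\Big/\sum_{\theta(d)>0}\mathcal A_d\mathcal A_{-d}\cong K_{\mathbf T}(X).$$
Degree zero commutators are redundant here, because the proof of Lemma 5.2 shows that $R$ surjects onto the left side.

## 3. Proof of Theorem A

Let $\zeta=e^{2\pi i/k}$. For $s\in\mathbb A^1$, evaluate a quasimap in $\mathsf{QM}^d_{\mathrm{rel}\,\infty}$ at the points $s,s\zeta,\dots,s\zeta^{k-1}$ of the parametrized component. This gives a morphism
$$\mathbb A^1\times\mathsf{QM}^d_{\mathrm{rel}\,\infty}\to[Z/G]^k .$$
It is $\mu_k\times\mathbf T$-equivariant, with the trivial action on $\mathbb A^1$. Pull back $\tau^{\boxtimes k}$ and tensor with $\hat{\mathcal O}\otimes\sigma|_0$. By homotopy invariance of the equivariant K-theory of coherent sheaves, the restrictions to $s=0$ and $s=1$ agree.

At $s=0$ the morphism is $\mathrm{ev}_0$ followed by the diagonal. The insertion is therefore $(P^k(\tau)\sigma)|_0$, and its push-forward is $\hat V^{P^k(\tau)\sigma}$. At $s=1$ the push-forward is $Q\Psi^k_\tau\hat V^\sigma$, by (Q1). Finally, $P^k\equiv\psi^k$ modulo $\Phi_k(q)$. ∎

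We also record the standard identity
$$\nabla_L\hat V^\sigma=\hat V^{L\sigma}.\tag{3.1}$$
It follows from (Q1) and the equality $\det H^\bullet(L\otimes\pi^*\mathcal O_\infty)=q^{-\deg L}L|_0$ on $\mathsf{QM}_{\mathrm{rel}\,\infty}$.

## 4. A shuffle algebra

We compare both sides of Theorem B with an explicit module $\mathsf M$. In this section $q$ and $\hbar$ are independent.

For $d\in\mathbb N^{I\cup o}$, let $\mathcal P_d$ be the ring of Laurent polynomials over $\Bbbk$ in $d_i$ variables of colour $i$, symmetric in each colour. Put
$$\kappa_{ij}(x)=\prod_{e:j\to i}(1-t_ex)\prod_{e:i\to j}(1-\hbar t_e/x)\cdot\Big(\frac{1-\hbar x}{1-x}\Big)^{[i=j]}.$$
For coloured alphabets $Y,Y'$ let $\kappa(Y,Y')=\prod_{y\in Y,\,y'\in Y'}\kappa_{i(y)i(y')}(y/y')$. The usual shuffle product
$$\phi*\phi'=\sum_{Y\sqcup Y'}\phi(Y)\,\phi'(Y')\,\kappa(Y,Y')$$
makes $\mathcal P=\bigoplus\mathcal P_d$ an associative algebra.

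Let $\delta_d=\prod(1-\hbar y/y')$, over all ordered pairs of variables of the same colour, including $y=y'$. Put $\delta=\delta_{\mathbf v}$. Let $\mathcal S\subset\mathcal P$ be the subalgebra generated by all $\delta_d\mathcal P_d$. Each $\mathcal S_d$ is an ideal of $\mathcal P_d$ for ordinary multiplication. Put $\mathsf S=\mathcal S_{\mathbf v}\cap R$.

For a proper subset $A\subset J$ of type $d$, write $\kappa_A=\kappa(x_A,x_{A^c})$ and $\theta(A)=\theta(d)$. Let $\mathsf S_A$ be the degree zero part of the span of $\mathcal S_d(x_A)\,\mathcal S_{\mathbf v-d}(x_{A^c})$. It is an ideal of $\mathsf P^{W_A}$.

Define $\mathsf M$ as the quotient of $\tilde\Lambda\otimes\mathsf S$ by the span of the twisted commutators
$$\operatorname{Sym}\big(g\,\kappa_A-z^{|A|}g(q^Ax)\,\kappa_{A^c}\big),\qquad g\in\mathsf S_A,\quad\theta(A)>0.\tag{4.1}$$

**Theorem C.** *There is an isomorphism $\mathsf M\cong\tilde\Lambda\otimes K_{\mathbf T}(X)$ sending $\delta\tau$ to $\hat V^\tau$ for all $\tau\in R$.*

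This is proved in §6. Let $\mathsf U$ be the span of all $\operatorname{Sym}(g\kappa_A)$ with $\theta(A)>0$ and $g\in\mathsf S_A$. Let $\mathsf U'\supset\mathsf U$ be the same span with $g\in\mathsf P^{W_A}$.

**Lemma 4.1.** *Every homogeneous component of $\phi\in\mathsf S$, for the degree in the variables $x_A$, lies in $\mathsf S_A$.*

*Proof.* A product $(f_1\delta_{d_1})*\dots*(f_m\delta_{d_m})$ is a sum over ordered partitions $J=B_1\sqcup\dots\sqcup B_m$. Group the terms by the types of the sets $B_j\cap A$.

In each group, expand the $f_j$, and all factors involving variables from both $A$ and $A^c$, in the region $x_A\ll x_{A^c}$. Each homogeneous coefficient is a Laurent polynomial, symmetric in every $B_j\cap A$ and every $B_j\setminus A$. The remaining factors are the $\delta$'s and $\kappa$'s of a shuffle product in $x_A$ and of one in $x_{A^c}$. ∎

For disjoint $B,B'\subset J$, let $n(B,B')$ be the number of weights $\beta$ involving one index from each set. We have $n(B,B^c)>0$ for proper $B$, since otherwise every representation would be decomposable and $X$ would be empty.

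Put $\epsilon=\sqrt2\,\theta$. For a monomial $x^\chi$ write $\chi(B)=\sum_{b\in B}\chi_b$. Let $R_{\rm win}\subset R$ consist of the elements all of whose monomials satisfy
$$|\chi(B)-\epsilon(B)|<\tfrac12\,n(B,B^c)\quad\text{for all proper }B.\tag{4.2}$$
It is a finitely generated $\Bbbk$-module.

**Lemma 4.2.** *Modulo (4.1), every $\phi\in\tilde\Lambda\otimes\mathsf S$ is congruent to an element that also lies in $\tilde\Lambda\otimes R_{\rm win}$. Hence $\mathsf M$ is finitely generated over $\tilde\Lambda$, and $\mathsf S=(\mathsf S\cap R_{\rm win})+\mathsf U$.*

*Proof.* Assume $\phi\neq0$. Let $r$ be the least real number such that
$$h(\chi,B):=\chi(B)-\epsilon(B)+\tfrac r2\,n(B,B^c)\ge0$$
for all monomials $x^\chi$ of $\phi$ and all $B$. The possible values of $r$ lie in finitely many arithmetic progressions, none containing $1$. If $r<1$ we are done, so suppose $r>1$.

Call a proper set $B$ *tight* if $h(\chi,B)=0$ for some monomial of $\phi$. We will preserve all the inequalities and reduce the number of tight sets. Repeating this lowers $r$, and the process terminates.

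Choose a tight set $A$ so that whichever of $A,A^c$ omits $o$ is as large as possible. Let $g$ be the component of $\phi$ of lowest degree in $x_A$. By Lemma 4.1, $g\in\tilde\Lambda\otimes\mathsf S_A$.

From the definition of $\kappa$ we can write $\kappa_A=m\kappa'$ and $\kappa_{A^c}=\hbar^jm\kappa''$, with the same invertible $W_A$-invariant monomial $m$. Here $\kappa'$ and $\kappa''$ are products of factors $(1-c\,x_a/x_b)^{\pm1}$ with $a\in A$, $b\notin A$ and $c\in\Bbbk^\times$. The exponents belonging to $(a,b)$ add up to $n(\{a\},\{b\})$.

One of $A,A^c$ has $\theta>0$. Apply (4.1) to that set and to $g/m$. Since $1-cz^d$ is invertible for $d\neq0$, a unit multiple of this relation is
$$\psi=\operatorname{Sym}(g\xi),\qquad \xi=c'\kappa'+c''\kappa'',\qquad c',c''\in\tilde\Lambda,\quad c'+c''=1.$$

Let $\operatorname{ord}_B$ be the order of vanishing when the variables $x_B$ are scaled to zero together. Then $\operatorname{ord}_B\xi\ge-n_B$, where $n_B=n(A\setminus B,B\setminus A)$. Counting weights gives
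$$h(\chi,A)+h(\chi,B)=h(\chi,A\cap B)+h(\chi,A\cup B)+r\,n_B.$$
The monomials of $g$ have $h(\chi,A)=0$. Taking the minimum over them,
$$\operatorname{ord}_B(g\xi)-\epsilon(B)+\tfrac r2n(B,B^c)\ \ge\ \min_\chi\big[h(\chi,A\cap B)+h(\chi,A\cup B)\big]+(r-1)n_B\ \ge0 .$$
The left side can vanish only if $n_B=0$ and some $\chi$ has $h=0$ at $A\cap B$ and $A\cup B$, and hence at $B$. Tightness is $W$-invariant. So $\phi-\psi$ satisfies all the inequalities and has no new tight sets.

Now let $B\neq A$ have the same type as $A$. If $o\notin A$, then $A\cup B$ is proper and is not tight, by the choice of $A$. If $o\in A$, the same holds for $A\cap B$. In both cases the left side above is positive.

Therefore only the untranslated term $g\xi$ contributes to the lowest $x_A$-component of $\psi$, and it contributes $g$. So $A$ is not tight for $\phi-\psi$.

The last assertion follows by setting $z=0$ and $q=1$. ∎

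**Lemma 4.3.** $\mathsf S\cap\mathsf U'=\mathsf U$.

*Proof.* By Lemma 4.2 it suffices to show $R_{\rm win}\cap\mathsf U'=0$. Let $M'=M\oplus\hbar\mathfrak g$ be the representation space of the tripled quiver, with the same notion of stability.

Consider the locus in $M'$ where the basis vectors indexed by $A^c$ span a subrepresentation. Up to a unit, the numerator of $\kappa_A$ is its Koszul class. By Weyl's formula, $\operatorname{Sym}(g\kappa_A)$ is supported on the $G$-saturation of this locus, which is unstable when $\theta(A)>0$. Hence $\mathsf U'$ restricts to zero in $K_{G\times\mathbf T}(M'^s)$.

It remains to show that restriction is injective on $R_{\rm win}$. We use Halpern-Leistner's theorem [HL, Theorem 2.10]. For each Kempf–Ness stratum, with cocharacter $\lambda$, let $\eta_\lambda$ be the $\lambda$-weight of the determinant of its conormal bundle, and choose $\eta_\lambda$ consecutive integers. Let $\mathcal G$ be the category of equivariant complexes whose $\lambda$-weights along the centre of each stratum lie among the chosen integers. The theorem says that restriction from $\mathcal G$ to the equivariant derived category of $M'^s$ is an equivalence.

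Here $\eta_\lambda=\sum_\beta|\langle\beta,\lambda\rangle|$. Write $\lambda=\sum B_j$ for a chain of proper subsets $B_j$. Then $\eta_\lambda=\sum n(B_j,B_j^c)$, so (4.2) confines $\langle\chi,\lambda\rangle$ to an open interval of length $\eta_\lambda$.

We may therefore choose $\mathcal G$ to contain the bundles associated with all representations whose weights satisfy (4.2). Their characters span $R_{\rm win}$, because (4.2) is convex and $W$-invariant. The map $K_{G\times\mathbf T}(M'^s)\cong K_0(\mathcal G)\to R$ is then a left inverse to restriction on $R_{\rm win}$. ∎

## 5. The Coulomb side

In this section $q=\hbar$.

### 5.1. A Rees algebra

For $d\in\mathbb N^{I\cup o}$, let $\mathcal C_d\subset\mathcal D$ consist of the operators $\sum_{\lambda\in\mathbb N^J,\,|\lambda|=d}f_\lambda u^\lambda$ whose image modulo $u^J=1$ lies in $\mathcal A$. Then $\mathcal C=\bigoplus\mathcal C_d$ is an algebra, $\mathcal C_0=R$, and $u=u^J\in\mathcal C_{\mathbf v}$ is central.

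By (C), each $\mathcal C_d$ maps isomorphically onto a $\Bbbk$-direct summand of $\mathcal A$, and these summands exhaust every homogeneous component of $\mathcal A$. Both $\mathcal C$ and $\mathcal C/u\mathcal C$ are free over $\Bbbk$.

Filter $\mathcal C$ by
$$\ell(\lambda)=\sum_{\{a,b\}\subset J}|\lambda_a-\lambda_b|,$$
where the pairs have arbitrary colours. This function strictly increases along the dominance order. It is subadditive, with equality for $\lambda,\nu$ exactly when $(\lambda_a-\lambda_b)(\nu_a-\nu_b)\geq0$ for all $a,b$. In that case $\gamma_\lambda u^\lambda\cdot\gamma_\nu u^\nu=\gamma_{\lambda+\nu}u^{\lambda+\nu}$.

Let $\rho_\lambda$ be the symbol of $\gamma_\lambda u^\lambda$. Then (C) gives
$$\operatorname{gr}\mathcal C=\Big(\bigoplus_{\lambda\in\mathbb N^J}\mathsf P\rho_\lambda\Big)^W,$$
with $\rho_\lambda\rho_\nu=\rho_{\lambda+\nu}$ in the case of equality and $\rho_\lambda\rho_\nu=0$ otherwise. The summand of the orbit $W\lambda$ is $\mathsf P^{W_\lambda}$.

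Subsets are minimal in the dominance order. So $\mathcal C_{|A|}$ contains
$$E_A(f)=\operatorname{Sym}(f\gamma_Au^A),\qquad f\in\mathsf P^{W_A}.$$
Every nonzero $\lambda\in\mathbb N^J$ is the sum of a unique chain of nonempty subsets, namely its upper level sets.

**Lemma 5.1.** *List this chain in any order as $A_1,\dots,A_m$. The symbols of the products $E_{A_1}(f_1)\cdots E_{A_m}(f_m)$ span the summand $\mathsf P^{W_\lambda}$. If we put $x_o=1$ and use only polynomials $f_j$, they span the polynomials in that summand.*

*Proof.* Only tuples of subsets that form a chain survive in $\operatorname{gr}\mathcal C$, and they form one $W$-orbit. The coefficient of $\rho_\lambda$ is $\prod_jf_j(q^{-A_1-\dots-A_{j-1}}x)$.

The $j$-th factor supplies the symmetric functions in $x_{A_j}$ and in $x_{A_j^c}$, with the variables on each level of $\lambda$ rescaled by a power of $q$. Start with the smallest set and divide the corresponding monic polynomials. This gives the symmetric functions on each level in turn, and these generate $\mathsf P^{W_\lambda}$. ∎

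In particular, the $E_A(f)$ generate $\mathcal C$ over $R$.

**Lemma 5.2.** *(a) We have $\mathcal C_{\mathbf v}=Ru+\sum_{\theta(d)>0}\mathcal C_d\,\mathcal C_{\mathbf v-d}$. (b) The map $\Lambda\otimes R\to M_{\rm eq}$ is surjective.*

*Proof.* Let $\lambda$ be a nonzero cocharacter with trivial class in $\pi_1(G)$. Write it as the sum of a chain of proper subsets $A_j$. Since $\sum\theta(A_j)=0$ and no term vanishes, we may order them so that $\theta(A_1)>0$. Put
$$a=E_{A_1}(f_1),\qquad b=E_{A_2}(f_2)\cdots E_{A_m}(f_m).$$
The symbols of the products $ab$ span $\mathsf P^{W_\lambda}$. Induction on $\ell$ proves (a).

For (b), put $x_o=1$ and $D=\prod x_a$, and fix $s,n\ge0$. Let $D^sf_1,f_2,\dots,f_m$ run over homogeneous polynomials of total degree $n$. The symbols of $ab$ and $ba$ lie in $D^{-s}$ times the finite $\Bbbk$-module of $W_\lambda$-invariant polynomials of degree $n$, and those of $ab$ span it.

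By Nakayama's lemma, the symbols of $ab-z^{|A_1|}ba$ span its extension to $\Lambda$. As $s$ and $n$ vary we obtain all of $\Lambda\otimes\mathsf P^{W_\lambda}$. Induction on $\ell$ proves (b). ∎

### 5.2. From shuffles to difference operators

For $\lambda\in\mathbb N^J$ let $Y^\lambda$ be the coloured alphabet $\{q^{-j}x_a:0\le j<\lambda_a\}$. Let $Y_i$ be the sum of its letters of colour $i$, let $V_i=\sum_{i(a)=i}x_a$, and let ${}^*$ invert all monomials.

For a Laurent polynomial without constant term, write $\wedge[\sum n_mm]=\prod(1-m)^{n_m}$. Define
$$\omega_\lambda=\wedge\Big[\sum_{e:i\to j}t_eY_j(V_i^*-Y_i^*)-\sum_iY_i\big(V_i^*-(1-q)Y_i^*\big)\Big].$$
There is no constant term, because $V_i^*-(1-q)Y_i^*=\sum_{i(a)=i}q^{\lambda_a}x_a^{-1}$. For $\phi\in\mathcal P_d$ put
$$\Theta(\phi)=\sum_{\lambda\in\mathbb N^J,\ |\lambda|=d}\phi(Y^\lambda)\,\omega_\lambda\,u^\lambda .$$

**Lemma 5.3.** *The map $\Theta:\mathcal P\to\mathcal D$ is an algebra homomorphism. It satisfies $\Theta(f\delta_d)=\sum_{A\subset J,\,|A|=d}f(x_A)\gamma_Au^A$. Moreover, $\mathcal C_d$ is the part of $\mathcal P_{\mathbf v}\cdot\Theta(\mathcal S_d)$ with degree zero coefficients.*

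*Proof.* Evaluate a shuffle product on $Y^\eta$. The factor $1-qy/y'$ kills every decomposition $Y\sqcup Y'$ except those with $Y=Y^\lambda$ and $Y'=Y^\nu(q^{-\lambda}x)$, where $\lambda+\nu=\eta$. So it suffices to prove
$$\omega_\lambda(x)\,\omega_\nu(q^{-\lambda}x)=\omega_{\lambda+\nu}(x)\,\kappa(Y,Y').\tag{5.1}$$
The substitution $x\mapsto q^{-\lambda}x$ replaces $V_i^*$ by $V_i^*-(1-q)Y_i^*$. Subtract the argument of $\wedge$ for $\omega_{\lambda+\nu}$ from the sum of the two arguments on the left. What remains is
$$\sum_{e:i\to j}t_e\big(Y_jY_i'^*+qY_j'Y_i^*\big)+(q-1)\sum_iY_iY_i'^*,$$
and its $\wedge$ is $\kappa(Y,Y')$. This proves (5.1).

Next, $\delta_d(Y^\lambda)=0$ if some $\lambda_a\ge2$, and $\delta_d(x_A)\omega_A=\gamma_A$. This gives the second assertion.

Symmetric functions of $x_A$ and of $x_J$ generate those of $x_{A^c}$. Hence $\mathcal P_{\mathbf v}\,\Theta(\delta_d\mathcal P_d)$ and $\Theta(\delta_d\mathcal P_d)\,\mathcal P_{\mathbf v}$ both equal the span of the $x_o^jE_A(f)$ with $|A|=d$. The last assertion now follows from Lemma 5.1. ∎

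For $c\in\mathcal C_{\mathbf v}$, let $\operatorname{ct}(c)$ be $\delta$ times the coefficient of $u$ in $c$. Since $\omega_J=\delta^{-1}$, Lemma 5.3 shows that $\operatorname{ct}:\mathcal C_{\mathbf v}\to\mathsf S$ is an $R$-bimodule map, and that
$$\operatorname{ct}\circ\,\Theta=\mathrm{id}_{\mathsf S},\qquad\Theta(\delta\tau)=\tau u\quad(\tau\in R).\tag{5.2}$$

**Lemma 5.4.** *Let $A$ be a proper subset of type $d$.*

*(a) For $a\in\mathcal C_d$ and $b\in\mathcal C_{\mathbf v-d}$, there is $g\in\mathsf S_A$ with*
$$\operatorname{ct}(ab)=\operatorname{Sym}(g\kappa_A),\qquad\operatorname{ct}(ba)=\operatorname{Sym}\big(g(q^Ax)\kappa_{A^c}\big).$$

*(b) The map $\Theta$ takes each relation (4.1) to a sum of elements $ab-z^dba$, with $a\in\mathcal C_d$ and $b\in\mathcal C_{\mathbf v-d}$.*

*(c) We have $\mathsf S=\delta R+\mathsf U$.*

*Proof.* (a) By Lemma 5.3, the coefficient of $u^A$ in $a$ is $g_1\omega_A$, with $g_1\in\mathcal P_{\mathbf v}\mathcal S_d(x_A)$. The coefficient of $u^{A^c}$ in $b$ is $g_2\omega_{A^c}$, with $g_2\in\mathcal P_{\mathbf v}\mathcal S_{\mathbf v-d}(x_{A^c})$. Both $g_1$ and $g_2$ have degree zero, so $g_1(q^{-A^c}x)=g_1(q^Ax)$. Take $g=g_1(x)g_2(q^{-A}x)$ and apply (5.1).

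(b) We may assume $g=\phi(x_A)\phi'(x_{A^c})$, with $\phi,\phi'$ homogeneous of degrees $m,-m$. The relation is then $\phi*\phi'-z^dq^m\phi'*\phi$. Put $a=\Theta(\phi)x_o^{-m}$ and $b=x_o^m\Theta(\phi')$. Then $ab=\Theta(\phi*\phi')$. Also $ba=q^m\Theta(\phi'*\phi)$, because every $\lambda$ of type $\mathbf v$ has $\lambda_o=1$.

(c) The map $\operatorname{ct}$ is surjective by (5.2). Apply it to Lemma 5.2(a) and use part (a). ∎

### 5.3. All trace relations come from degree $\mathbf v$

In [DKK], graded traces are constructed from modules attached to isolated fixed points. The next proposition replaces that construction.

Let $\mathfrak p=(q-1)$, a prime ideal of $\Lambda$. Put $\Lambda_s=\Lambda_{\mathfrak p}/\mathfrak p^s\Lambda_{\mathfrak p}$, and let $\mathbb F=\Lambda_1$ be the residue field. Since $\Sigma$ generates $\pi_1(G)$, each $z^d$ with $d\in\pi_1(G)$ defines a unit of $\Lambda_s$. If $d\neq0$, then $z^d\ne1$ in $\mathbb F$.

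Fix $s$. Let $H_n$ be the quotient of $\Lambda_s\otimes\mathcal C_{n\mathbf v}$ by the span of all $ab-z^dba$ with $a\in\mathcal C_d$ and $b\in\mathcal C_{n\mathbf v-d}$.

**Proposition 5.5.** *Multiplication by $u$ is injective from $H_{n-1}$ to $H_n$ for every $n\ge2$.*

*Proof.* **Step 1: reduction to $q=1$.** Make $\Lambda_s\otimes\mathcal C$ a $\mathcal C$-bimodule, multiplying the right action of $\mathcal C_d$ by $z^d$. Its Hochschild homology over $\Bbbk$ is graded, and $H_n$ is the degree $n\mathbf v$ part of $HH_0$.

Multiplication by $u$ is an injective bimodule map. Its cokernel is an iterated extension of copies of $\bar C=\mathbb F\otimes\mathcal C/u\mathcal C$. By the long exact sequences, it suffices to prove
$$HH_1(C,\bar C)_{n\mathbf v}=0\quad\text{for } n\ge2,\tag{5.3}$$
where $C=\mathbb F\otimes\mathcal C$ and the homology is now over $\mathbb F$. The algebra $C$ is commutative, by (C).

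**Step 2: a Koszul complex.** For each type $0<d<\mathbf v$, choose $A$ of that type and finitely many $R$-module generators $f$ of $\mathsf P^{W_A}$. Introduce a variable $y_j$ of degree $d$ for each resulting $E_A(f)$. With $R_{\mathbb F}=\mathbb F\otimes R$, Lemma 5.1 gives a surjection $S=R_{\mathbb F}[u,y]\to C$.

The induced map $HH_1(S,\bar C)\to HH_1(C,\bar C)$ is surjective, because any lift of a $1$-cycle is a $1$-cycle.

The ring $R_{\mathbb F}$ is a localization of a polynomial ring. So $HH_*(S,\bar C)$ is the Koszul homology of the operators $(1-z^{\deg g})g$, where $g$ runs over the polynomial generators of $S$. This operator is zero for $u$ and for the generators of $R_{\mathbb F}$. For $y_j$ it is a nonzero scalar multiple of $y_j$.

Thus $HH_1(S,\bar C)$ is the direct sum of the Koszul homology $H_1(y;\bar C)$ and of copies of $H_0(y;\bar C)=R_{\mathbb F}$ in degrees $0$ and $\mathbf v$. Moreover,
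$$H_1(y;\bar C)=\mathfrak a/(y)\mathfrak a,\qquad\mathfrak a=\ker\big(R_{\mathbb F}[y]\to\bar C\big).$$
It remains to show that $\mathfrak a$ is generated in degrees $d$ and $d+d'$, with $0<d,d'<\mathbf v$. None of these degrees equals $n\mathbf v$ for $n\ge2$.

**Step 3: the relations are quadratic.** Consider the surjection $R_{\mathbb F}[y]\to\operatorname{gr}\bar C$. It respects the finer grading by the multiset of types of the variables. A monomial containing two incomparable types is divisible by a quadratic monomial in the kernel.

Now consider a chain of types $d_1\ge\dots\ge d_m$, represented by $A_1\supset\dots\supset A_m$ with sum $\lambda$. Put $p_i(t)=\prod_{i(a)=i}(t-x_a/x_o)$. The $R$-algebra $\mathsf P^{W_{A_j}}$ represents tuples of monic divisors of the $p_i$, of degrees $d_j$. The algebra $\mathsf P^{W_\lambda}$ represents $m$ such tuples, each dividing the preceding one.

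Each divisibility condition involves only two tuples. So the kernel of
$$\mathsf P^{W_{A_1}}\otimes_R\dots\otimes_R\mathsf P^{W_{A_m}}\to\mathsf P^{W_\lambda}$$
is generated by the kernels for adjacent pairs. Consequently the relations of $\operatorname{gr}\bar C$ are generated by relations linear or quadratic in $y$.

Each of these lifts to an element of $\mathfrak a$ of the same degree, by subtracting terms of lower filtration. The lifts generate $\mathfrak a$, by induction on the filtration. This proves (5.3). ∎

## 6. The Higgs side

Here $q$ and $\hbar$ are independent again.

**Proposition 6.1.** *If $\tau\in R$ restricts to zero on $X$, then $\delta\tau\in\mathsf U$.*

*Proof.* We use $G\times\mathbf T$-equivariant K-theory of coherent sheaves. Multiply the Koszul complex of $\mu$ by $\tau$. This gives a class on $Z$ that vanishes on the stable locus, so it comes from the unstable locus $Z^{us}$. Its push-forward to $M$ is $\delta\tau/(1-\hbar)\in R$. By Lemma 4.3, it suffices to show that every class on $Z^{us}$ pushes forward into $\mathsf U'$.

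**Stratification.** For $m\in Z^{us}$, the subrepresentations minimizing $\theta$ are closed under intersection. Let $U$ be the smallest one. It is characterized by two open conditions:
$$\text{nonzero quotients of }U\text{ have }\theta<0,\qquad\text{subrepresentations of }V/U\text{ have }\theta\ge0.\tag{6.1}$$
They imply $\operatorname{Hom}(U,V/U)=0$.

Let $Z_d$ be the locus where $\dim V/U=d$; it can be nonempty only if $\theta(d)>0$. Order these types by $\theta(d)$, then by total dimension, breaking ties arbitrarily.

Let $\tilde Z_d$ parametrize points of $Z$ together with a subrepresentation of codimension $d$. The map $\tilde Z_d\to Z$ is proper, and its image lies in $Z_d$ and the later strata. The preimage $\tilde Z_d^\circ$ of $Z_d$ is the locus (6.1). There the map is bijective, and it is unramified because $\operatorname{Hom}(U,V/U)=0$. So it identifies $\tilde Z_d^\circ$ with $Z_d$, up to nilpotents.

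By the localization sequence and descending induction on $d$, it is enough to extend each class on $\tilde Z_d^\circ$ to a class on $\tilde Z_d$ whose push-forward lies in $\mathsf U'$.

**Extension.** Choose $A$ of type $d$, and let $U$ be spanned by the basis vectors indexed by $A^c$. The points of $M$ preserving $U$ form $M_0\oplus M_+$, where $M_0$ is block diagonal. The space $\tilde Z_d$ is induced from $Z\cap(M_0\oplus M_+)$ along the stabilizer of $U$. We may work equivariantly for its Levi factor.

On $M_0\oplus M_+$, the moment map has a diagonal part $\mu_0$ and an off-diagonal part
$$\mu_+:M_+\to\hbar^{-1}\bigoplus_i\operatorname{Hom}(V_i/U_i,U_i),$$
which is linear over $M_0$. The cokernel of $\mu_+$ is dual to $\operatorname{Hom}(U,V/U)$. So over the open part (6.1) of $\mu_0^{-1}(0)$, the zero locus of $\mu_+$ is a vector bundle, and every class on it is pulled back from the base.

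Extend the class on the base to $\mu_0^{-1}(0)$, pull it back to $\mu_0^{-1}(0)\times M_+$, and tensor with the Koszul complex of $\mu_+$. This extends the given class.

In its push-forward to $M$, the Koszul complex of $\mu_+$ contributes $\prod(1-\hbar x_a/x_b)$, over $a\in A$ and $b\notin A$ of the same colour. The inclusion $M_0\oplus M_+\subset M$ contributes the arrow factors of $\kappa_A$, up to a unit. Weyl's formula contributes the denominator and the symmetrization. The result has the form $\operatorname{Sym}(g\kappa_A)$, so it lies in $\mathsf U'$. ∎

**Proposition 6.2.** *If $\tau\in\tilde\Lambda\otimes R$ and $\delta\tau=0$ in $\mathsf M$, then $\hat V^\tau=0$.*

*Proof.* We extend scalars in K-theory to the fraction field of $\Bbbk[q]$. Let $\iota:X\to\tilde X=M^s/G$ be the inclusion. Both varieties have proper $\mathbf T$-fixed loci.

By (Q3), write the diagonal of $X$ as $\sum a_j\boxtimes b_j$ with tautological classes. Every class $F$ on $X$ then equals $\sum a_j\,\chi(\tilde X,b_j\,\iota_*F)$. So $\iota_*$ is injective, and by (Q2) it suffices to prove $\iota_*V^\tau=0$.

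**The vertex formula.** For $n\in\mathbb Z$ put $(y)_n=\prod_{j\ge0}(1-q^jy)/(1-q^{j+n}y)$. For a cocharacter $\lambda$ put
$$c_\lambda=\prod_\beta\frac{(\hbar\beta)_{\langle\beta,\lambda\rangle}}{(q\beta)_{\langle\beta,\lambda\rangle}}\ \prod_\alpha\frac{(q\alpha)_{\langle\alpha,\lambda\rangle}}{(q\hbar\alpha)_{\langle\alpha,\lambda\rangle}} .$$
The localization formula for the vertex (compare [AO1, Appendix]) reads
$$(1-\hbar)\,\iota_*V^\tau=\sum_\lambda z^{|\lambda|}\,c_\lambda(x)\,(\delta\tau)(q^\lambda x).\tag{6.2}$$

We recall why. A rotation-fixed quasimap nonsingular at $\infty$ has the form $t^\lambda m$. Here $\lambda$ is dominant, and $m\in Z\cap M^s\cap M^{\lambda\ge0}$ is defined up to the parabolic subgroup $G^{\lambda\ge0}$. The fixed obstruction theory is that of the equations $\mu=0\in\hbar^{-1}\mathfrak g^{\lambda\ge0}$ on the smooth variety $(M^s\cap M^{\lambda\ge0})/G^{\lambda\ge0}$.

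The push-forward to $\tilde X$ is therefore computed by Koszul complexes and Weyl's formula. Together with the moving part and the twist in $\hat{\mathcal O}$, the term indexed by $\lambda$ is the product of:

- the Koszul class $\delta/(1-\hbar)$ of $X$;
- the factor $(\hbar\beta)_{\langle\beta,\lambda\rangle}/(q\beta)_{\langle\beta,\lambda\rangle}$ for each $\beta$, and the inverse of such a factor for each root;
- the descendant $\tau(q^\lambda x)$.

Since $(1-\hbar\alpha)/(\hbar\alpha)_n=(1-q^n\hbar\alpha)/(q\hbar\alpha)_n$, this is (6.2).

**Interpreting the terms separately.** Let $\mathsf H$ be the localized $\mathbf T$-equivariant K-theory of $M^s/T$, and put $\Delta=\prod_{\alpha>0}(1-\alpha)$. Pull-back from $\tilde X$ followed by multiplication by $\Delta$ is injective, since push-forward along the flag bundle gives multiplication by $\#W$.

For $j\ne0$ and any monomial $m$ in $x,t_e,\hbar$, the class $1-q^jm$ is invertible in $\mathsf H$. Indeed, on each fixed component $m$ is a character of $\mathbf T$ times a unipotent class.

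For $\phi$ a Laurent polynomial of degree zero, or such a polynomial times some $\kappa_A$, define
$$\mathsf V(\phi)=\sum_\lambda z^{|\lambda|}\,\Delta\,c_\lambda(x)\,\phi(q^\lambda x).$$
The only denominators not involving $q$ are factors $1-\alpha$. They come from $c_\lambda$ when $\langle\alpha,\lambda\rangle<0$, and from $\phi$ when $\langle\alpha,\lambda\rangle=0$. Each pair $\pm\alpha$ occurs at most once, so $\Delta$ cancels them. Hence each term defines an element of $\mathsf H$.

The numerator of $c_\lambda$ contains the Koszul class of $M^{\lambda\ge0}$, up to a unit. On $M^{\lambda\ge0}$, the upper level sets of $\lambda$ span subrepresentations. So the term vanishes in $\mathsf H$ unless all proper upper level sets have $\theta>0$. Such $\lambda$ have degree in $\Sigma$, and there are finitely many in each degree. Thus $\mathsf V(\phi)\in\mathsf H[[z^\Sigma]]$.

**The relations.** Directly from the definitions,
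$$c_{\lambda+A}(x)=c_\lambda(x)\,c_A(q^\lambda x),\qquad c_A(x)\,\kappa_A(q^Ax)=\kappa_{A^c}(x).$$
Replacing $\lambda$ by $\lambda+A$ in the sum gives
$$\mathsf V(g\kappa_A)=z^{|A|}\,\mathsf V\big(g(q^Ax)\kappa_{A^c}\big).$$
So the $\tilde\Lambda$-linear extension of $\mathsf V$ kills (4.1). If $\delta\tau=0$ in $\mathsf M$, then $\mathsf V(\delta\tau)=0$, and (6.2) gives $\iota_*V^\tau=0$. ∎

**Proof of Theorem C.** By Lemma 4.2, $\mathsf M$ is finitely generated. By definition, $\mathsf M/\mathfrak m\mathsf M=(\mathsf S/\mathsf U)[q^{\pm1}]$.

The statement of Lemma 5.4(c) does not involve $q$. Together with Nakayama's lemma, it shows that $\tau\mapsto\delta\tau$ maps $\tilde\Lambda\otimes R$ onto $\mathsf M$. By Proposition 6.2, the rule $\delta\tau\mapsto\hat V^\tau$ therefore defines a map
$$\mathsf M\to\tilde\Lambda\otimes K_{\mathbf T}(X).$$
Modulo $\mathfrak m$, this map is surjective by (Q3) and injective by Proposition 6.1.

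By Nakayama's lemma the map is surjective. Its target is free, so it splits. Its kernel is then finitely generated and vanishes modulo $\mathfrak m$, so it is zero. ∎

## 7. Proof of Theorem B

Put $\bar{\mathsf M}=\mathsf M/(q-\hbar)$. By Theorem C, $\bar{\mathsf M}\cong M_{\rm Kah}$ through $\delta\tau\mapsto\hat V^\tau$. In particular, $\bar{\mathsf M}$ is free over $\Lambda$. Only the capped vertex is specialized here, so possible poles of the bare vertex at $q=\hbar$ play no role.

**Part 1.** By Lemma 5.4(b) and (5.2), the map $\Theta$ followed by $u\mapsto1$ induces
$$\bar{\mathsf M}\to M_{\rm eq},\qquad\delta\tau\mapsto\tau.$$
This map is surjective by Lemma 5.2(b).

For injectivity, suppose $\tau\in\Lambda\otimes R$ vanishes in $M_{\rm eq}$. Then $\tau$ is a finite $\Lambda$-linear combination of elements $ab-z^dba$. Lift all the $a$ and $b$ to $\mathcal C$, multiplying by powers of $u$ so that all the products have the same degree $n\mathbf v$.

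Since $\mathcal C_{n\mathbf v}$ is a direct summand of $\mathcal A$, we get $\tau u^n=0$ in $H_n$. By Proposition 5.5, $\tau u=0$ in $H_1$.

Next, $\operatorname{ct}$ induces a map $H_1\to\Lambda_s\otimes_\Lambda\bar{\mathsf M}$. We check that it kills $ab-z^dba$ for $a\in\mathcal C_d$ and $b\in\mathcal C_{\mathbf v-d}$:

- If $\theta(d)>0$, this is Lemma 5.4(a).
- If $\theta(d)<0$, write $ab-z^dba=-z^d(ba-z^{\mathbf v-d}ab)$ and use the first case.
- If $d=0$ or $d=\mathbf v$, use that $\operatorname{ct}$ is an $R$-bimodule map.

Hence $\delta\tau=\operatorname{ct}(\tau u)$ vanishes in $\Lambda_s\otimes_\Lambda\bar{\mathsf M}$ for every $s$. The module $\bar{\mathsf M}$ is free, and $\Lambda$ embeds in $\varprojlim_s\Lambda_s$ by Krull's intersection theorem. So $\delta\tau=0$ in $\bar{\mathsf M}$.

This proves that the two maps from $\Lambda\otimes R$ are surjective with the same kernel. By (3.1), the difference operator of $L$ on both quotients is induced by $f(z)\otimes\tau\mapsto f(q^Lz)\otimes L\tau$. So the isomorphism is one of $q$-difference modules.

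**Part 2.** Modulo $q-1$, both surjections are ring homomorphisms. For $B_z$ this is clear, and for quantum K-theory it is (Q1). They have the same kernel by Part 1.

**Part 3.** Represent an element of $B_z$ by $\sum z^d\tau_d\in\Lambda\otimes R$. It corresponds to $\mathcal F=\sum z^d\hat\tau_d$. Lonergan's action sends the class of $\sigma\in R$ in $M_{\rm eq}/\Phi_k(q)$ to the class of $\sum z^{kd}\psi^k(\tau_d)\sigma$. By Theorem A, the image of this class in $M_{\rm Kah}/\Phi_k(q)$ is
$$\sum_dz^{kd}\,\hat V^{\psi^k(\tau_d)\sigma}=Q\psi^k_{\mathcal F}\,\hat V^\sigma .$$
The classes of $\sigma\in R$ span over $\Lambda$, so the two actions agree.

Finally, $\mathcal A$, $K_{\mathbf T}(X)$ and $\hat V$ all commute with restriction to a subtorus of the flavour torus. Part 1 for a subtorus therefore follows by base change, and Parts 2 and 3 follow from it as above. ∎

## References

- [AO1] M. Aganagic, A. Okounkov, *Quasimap counts and Bethe eigenfunctions*, Mosc. Math. J. 17 (2017).
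- [AO2] M. Aganagic, A. Okounkov, *Elliptic stable envelopes*, J. Amer. Math. Soc. 34 (2021).
- [BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II*, Adv. Theor. Math. Phys. 22 (2018).
- [BL] S. Bai, J. H. Lee, *Quantum Adams operations in quasimap K-theory*, arXiv:2510.09335.
- [DK] I. Dumanski, V. Krylov, *K-theoretic Hikita conjecture for quiver gauge theories*, arXiv:2509.06226.
- [DKK] H. Dinkins, I. Karpov, V. Krylov, *The quantum Hikita conjecture via quasimaps*, arXiv:2608.16746.
- [FT1] M. Finkelberg, A. Tsymbaliuk, *Multiplicative slices, relativistic Toda and shifted quantum affine algebras*, Progr. Math. 330 (2019).
- [FT2] M. Finkelberg, A. Tsymbaliuk, *Shifted quantum affine algebras: integral forms in type A*, Arnold Math. J. 5 (2019).
- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
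- [HLS] D. Halpern-Leistner, S. Sam, *Combinatorial constructions of derived equivalences*, J. Amer. Math. Soc. 33 (2020).
- [HMSW] J. Hu, A. Mathas, L. Shi, B. Webster, *The center conjecture for cyclotomic Hecke algebras and cohomology of quiver varieties*, arXiv:2610.25101.
- [JN] S. Jindal, A. Neguţ, *K-theoretic Hall algebras and Coulomb branches*, arXiv:2605.19487.
- [KMP] J. Kamnitzer, M. McBreen, N. Proudfoot, *The quantum Hikita conjecture*, Adv. Math. 390 (2021).
- [KS] P. Koroteev, A. Smirnov, *On the quantum K-theory of quiver varieties at roots of unity*, arXiv:2412.19383.
- [Lo] G. Lonergan, *Steenrod operators, the Coulomb branch and the Frobenius twist*, Compos. Math. 157 (2021).
- [MN] K. McGerty, T. Nevins, *Kirwan surjectivity for quiver varieties*, Invent. Math. 212 (2018).
- [MW] D. Muthiah, A. Weekes, *Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras*, arXiv:2607.24711.
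- [Na] H. Nakajima, *Quiver varieties and finite dimensional representations of quantum affine algebras*, J. Amer. Math. Soc. 14 (2001).
- [OA] OpenAI, *The equivariant cohomological Hikita conjecture for arbitrary quivers*, preprint (2026), github.com/openai/math.
- [Ok] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, IAS/Park City Math. Ser. 24 (2017).
- [PSZ] P. Pushkar, A. Smirnov, A. Zeitlin, *Baxter Q-operator from quantum K-theory*, Adv. Math. 360 (2020).
- [SV] Š. Špenko, M. Van den Bergh, *Non-commutative resolutions of quotient singularities for reductive groups*, Invent. Math. 210 (2017).
- [Ts] A. Tsymbaliuk, *Difference operators via GKLO-type homomorphisms: shuffle approach and application to quantum Q-systems*, Lett. Math. Phys. 113 (2023).
- [VV] M. Varagnolo, E. Vasserot, *The non symmetric Hikita conjecture*, arXiv:2611.27331.
- [We] A. Weekes, *Generators for Coulomb branches of quiver gauge theories*, arXiv:1903.07734.
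- [Xu] G. Xu, *Quantum Kirwan map and quantum Steenrod operation*, preprint (2024).
- [Zh] Z. Zhou, *Virtual Coulomb branch and vertex functions*, Duke Math. J. 172 (2023).
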